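\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{L_{\mathrm a}}
\newcommand{\Lm}{L_{\mathrm m}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Power-law bounds via switching]{Power-law bounds for the three-dimensional Ising and $\varphi^4$ models via switching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the magnetization of the nearest-neighbour Ising model on $\Z^3$ is bounded by a positive power of the distance to the critical point, and that the influence of plus boundary conditions decays polynomially at criticality. Both facts follow from a more general one: for every $d\ge3$, the magnetizations of the Ising and lattice $\varphi^4$ models are locally H\"older continuous on the closed quadrant $\beta,h\ge0$. The main step uses a switching identity to join two clusters at polynomial cost. For the $\varphi^4$ model, the switching takes place in a reweighted loop-soup and preserves its occupation field.
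\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Informal overview}
The phase transition of the three-dimensional Ising model is known to be continuous. One expects much more, namely that the magnetization vanishes like a power of the distance to the critical point. Power-law lower bounds have been known since the 1980s. The goal of this paper is to prove power-law upper bounds.

Take two independent copies of the model, with external fields $h$ and $h+k$. Together they can be described by a collection of clusters, some of which feel the additional field $k$. If the two magnetizations are noticeably different, then these clusters occupy a noticeable fraction of space. Each of them is thin, because of the infrared bound, so different ones must come close to each other. On the other hand, a fluctuation argument shows that they very rarely touch when $k$ is small.

To play these two facts against each other, one has to turn ``close'' into ``touching''. Doing so edge by edge has a cost that is exponential in the distance. We will instead reveal the two clusters, and use a switching identity in what remains to insert a whole connection at once. The cost is then the square of a two-point function.

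\subsection*{Background}
Throughout the paper, $d\ge3$.

\begin{itemize}
\item (The models). Let $\T=(\Z/N\Z)^d$, with $N\ge4$ even. For $\beta,h\ge0$, consider the probability measure proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}:\,x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x\Big)\prod_{x\in\T}\pi(d\sigma_x).
\]
For the Ising model, $\pi$ is uniform on $\{-1,1\}$. For the $\varphi^4$ model, $\pi(ds)=e^{-\lambda s^4-\rho s^2}ds$, where $\lambda>0$ and $\rho\in\R$ are fixed. Let $m_N(\beta,h)=\av{\sigma_0}$. For $h>0$, this converges as $N\to\infty$ to the magnetization $m(\beta,h)$, which is the $h$-derivative of the pressure. We set $m(\beta,0)=m(\beta,0+)$ and $\beta_c=\inf\{\beta:m(\beta,0)>0\}\in(0,\infty)$. We write $\av{\cdot}^+_{\Lambda_n,\beta,h}$ for the Ising measure in $\Lambda_n=\{-n,\dots,n\}^d$ with plus boundary conditions, and $\av{\cdot}^+_{\beta,h}$ for its limit.

\item (Behaviour near $\beta_c$). For the Ising model, Aizenman, Barsky and Fern\'andez \cite{ABF} proved that $m(\beta_c,h)\ge ch^{1/3}$ and $m(\beta,0)\ge c(\beta-\beta_c)^{1/2}$ for small positive $h$ and $\beta-\beta_c$. Aizenman and Fern\'andez \cite{AF} obtained matching upper bounds for $d>4$, and up to logarithms for $d=4$. Van Engelenburg, Garban, Panis and Severo \cite{EGPS} showed that $\av{\sigma_0}^+_{\Lambda_n,\beta_c,0}$ is of order $1/n$ for $d>4$, and is $n^{-1+o(1)}$ for $d=4$.

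For $d=3$, Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} proved that $m(\beta_c,0)=0$. Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS} did the same for the $\varphi^4$ model. These proofs go through the uniqueness of an infinite cluster and give no rate. For the Ising model with $\beta>\beta_c$, continuity of the magnetization and exponential decay of truncated correlations are known \cite{Bo,Ra,DGR}, but these results are not uniform as $\beta\downarrow\beta_c$.

\item (Switching). Werner \cite{W} showed that, as far as occupation times are concerned, conditioning two points to be connected in a critical cable-graph loop-soup is the same as adding an odd number of excursions between them. He pointed out that such an identity survives any reweighting by a function of the occupation field. He also applied it repeatedly, each time in the domain left by the previous step, to build connections in $\Z^3$ \cite[Section 6.2]{W}. The relative of this identity for the Ising model is the much older switching lemma for random currents \cite{GHS,Ai}. The two settings are linked by the fact that a random current is a loop-soup conditioned on its occupation times at the sites \cite{LW}.
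\end{itemize}

\subsection*{The power-law bounds}
We begin with the case that motivates the paper.

\begin{theorem}[The Ising model on $\Z^3$]\label{thm1}
There exists $C<\infty$ such that for all $\beta,h\ge0$ and $n\ge1$,
\[
m(\beta,h)\le C\big(h+(\beta-\beta_c)_+\big)^{1/150}
\qquad\text{and}\qquad
\av{\sigma_0}^+_{\Lambda_n,\beta_c,0}\le Cn^{-1/150}.
\]
\end{theorem}

The last quantity is also the one-arm probability of the critical FK-Ising model with wired boundary conditions. To our knowledge, no polynomial upper bound was known in dimension three for it, for $m(\beta_c,h)$, or for $m(\beta,0)$.

Theorem \ref{thm1} comes from a statement in which $\beta_c$ plays no special role. Set
\[
a_*=\frac1{32d+48}\ \text{ for the Ising model},\qquad a_*=\frac1{96d+144}\ \text{ for the $\varphi^4$ model}.
\]

\begin{theorem}[H\"older continuity of the magnetization]\label{thm2}
Consider the Ising or the $\varphi^4$ model on $\Z^d$, $d\ge3$. For every $a\in(0,a_*)$ and $T<\infty$, there exists $C<\infty$ such that
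\[
|m(\beta_1,h_1)-m(\beta_2,h_2)|\le C\big(|\beta_1-\beta_2|+|h_1-h_2|\big)^a
\]
for all $\beta_1,\beta_2,h_1,h_2\in[0,T]$.
\end{theorem}

\begin{corollary}\label{cor}
Consider the Ising model on $\Z^d$, $d\ge3$, and let $a\in(0,a_*)$ and $T<\infty$.
\begin{enumerate}
\item For every local function $f$, the map $(\beta,h)\mapsto\av f^+_{\beta,h}$ is $a$-H\"older on $[0,T]^2$. In particular, this holds for the energy density.
\item There exists $C<\infty$ such that $\av{\sigma_0}^+_{\Lambda_n,\beta,h}-m(\beta,h)\le Cn^{-a/(1+a)}$ for all $n\ge1$ and $\beta,h\in[0,T]$.
\end{enumerate}
\end{corollary}

A few comments are in order.
\begin{enumerate}
\item The exponent $1/150$ is far from the truth. The predicted values for $m(\beta_c,h)$, $m(\beta,0)$ and the one-arm probability are about $0.21$, $0.33$ and $0.52$. We have not optimized the argument, and we do not prove that these exponents exist.

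\item The closest earlier result is due to Hutchcroft \cite{H1}, who proved H\"older continuity of the Ising magnetization on nonamenable groups. He observed that the fluctuation argument of Aizenman, Kesten and Newman \cite{AKN,GGR} applies to percolation in a random environment, and hence to random currents. Lemmas \ref{contact1} and \ref{contact2} below are variants of this. Combining such an estimate with a two-point bound is also the scheme of \cite{H1,H2}. On a nonamenable graph, one can afford to open a path edge by edge. On $\Z^d$, this would only give a logarithmic bound.

\item The main new step is the gluing estimate, Proposition \ref{glue}. For Bernoulli percolation, Cerf \cite{Ce} passes from neighbouring to distant points using the FKG inequality, which is not available for our clusters. Switching replaces it.

\item We use no theorem of \cite{W} as a black box, but we borrow from it, for the $\varphi^4$ model, the remark on reweighting recalled above. Our gluing step also resembles its repeated use of switching. For the Ising model, the identity that we need is the classical switching lemma. For the $\varphi^4$ model, we derive it in a reweighted loop-soup, using the classical passage to the sum and difference of two copies \cite{Leb}. The resulting clusters play the role of the tangled currents of \cite{GPPS}. See also \cite{EHL} for cluster swapping between two copies of a spin model.
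\end{enumerate}

Section \ref{S2} sets up the clusters and the switching identity. In Section \ref{S3}, we state the gluing estimate and deduce Theorem \ref{thm2} from it. The estimate is proved for the Ising model in Section \ref{S4} and for the $\varphi^4$ model in Section \ref{S5}. Section \ref{S6} contains the proofs of Corollary \ref{cor} and Theorem \ref{thm1}. For the Ising model alone, Sections \ref{S2phi} and \ref{S5} can be skipped.

\section{Switching between two values of the field}\label{S2}

We fix $T$, and take $0\le\beta\le T$, $0<h\le T$ and $0<k\le1$. Constants $c,C$ may depend on $d,\lambda,\rho,T$ and on the exponents that we choose, but not on $N,\beta,h,k$. We write $\av\cdot$ and $\av\cdot'$ for the measures with parameters $(\beta,h)$ and $(\beta,h+k)$, and we set $M=m_N(\beta,h)$ and $M'=m_N(\beta,h+k)$.

We will also need \emph{depleted} models. For the Ising model, this means the model on the subgraph induced by a set $H\subset\T$, with free boundary conditions. For the $\varphi^4$ model, it means the model reweighted by $\exp(-\frac12\sum_z\mu(z)\sigma_z^2)$, for a \emph{mass} $\mu:\T\to[0,\infty)$.

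\subsection{Classical inputs}
The following facts hold for both models. The first three pass from the Ising model to the $\varphi^4$ model by the approximation of \cite{SG}.

\begin{itemize}
\item (Griffiths' inequalities, see \cite{FV}). Correlations and truncated two-point functions are non-negative. Correlations increase with the couplings and the field, and decrease under depletion.

\item (The GHS inequality \cite{GHS}). The third cumulants $\av{\sigma_x;\sigma_y;\sigma_z}$ are non-positive. Hence $m_N$ is concave in $h\ge0$, and summing over the edges $yz$ gives
\begin{equation}\label{ghs}
0\le\partial_\beta m_N\le2d\,m_N\,\partial_hm_N .
\end{equation}

\item (The Simon--Lieb inequality \cite{Si,Li}, see also \cite{DT}). In zero field on a finite graph, if $x\in S$ and $y\notin S$, then
\begin{equation}\label{sl}
\av{\sigma_x\sigma_y}\le\beta\sum_{u\in S,\ u'\notin S,\ u\sim u'}\av{\sigma_x\sigma_u}_S\,\av{\sigma_{u'}\sigma_y},
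\end{equation}
where $\av\cdot_S$ is the model on $S$ with free boundary conditions.

\item (The infrared bound \cite{FSS}). For every non-zero $q\in(2\pi\Z/N)^d\cap(-\pi,\pi]^d$,
\begin{equation}\label{ir}
0\le\sum_{y\in\T}e^{iq\cdot y}\av{\sigma_0;\sigma_y}\le\frac{C}{\beta|q|^2}.
\end{equation}
This does not require the single-site measure to be even, so it holds in any constant field.
\end{itemize}

In the $\varphi^4$ model, each moment of $\sigma_0$ is bounded uniformly in $N$ and in our parameters. Indeed, integration by parts gives
\[
4\lambda\av{\sigma_0^{2j+4}}=(2j+1)\av{\sigma_0^{2j}}+\Big\langle\sigma_0^{2j+1}\Big(h-2\rho\sigma_0+\beta\sum_{y\sim0}\sigma_y\Big)\Big\rangle,
\]
and by H\"older's inequality and translation invariance, the right-hand side is at most $C_j(1+\av{\sigma_0^{2j+4}}^{(j+1)/(j+2)})$.

\subsection{Clusters for the Ising model}\label{S2is}
Add a ghost vertex with spin $+1$. Join each site to it by two parallel edges: an \emph{anchoring edge} with coupling $h$ and a \emph{marking edge} with coupling $k$. Lattice edges have coupling $\beta$. A current is a family $(n_e)$ of non-negative integers, with weight $\prod_eJ_e^{n_e}/n_e!$, where $J_e$ is the coupling of $e$. Its sources are the vertices at which the sum of the incident $n_e$ is odd.

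Let $n$ and $n'$ be independent sourceless currents, sampled proportionally to their weights. The current $n'$ may use all edges, while $n$ may not use the marking edges. They correspond to $\av\cdot'$ and $\av\cdot$ respectively. An edge is \emph{open} if $n_e+n'_e>0$. A \emph{cluster} is a connected component of $\T$ for the open lattice edges. It is called
\begin{itemize}
\item \emph{anchored} if one of its sites has an open anchoring edge,
\item \emph{marked} if it is not anchored and one of its sites has an open marking edge,
\item \emph{plain} otherwise.
\end{itemize}
The \emph{occupation field} of a cluster $S$ is $L_S=1_S$.

A current with no source in $\T$ has no source at the ghost either, so the constraints only concern lattice sites. Moreover, lattice edges that leave a cluster carry no current. This has two consequences.

\emph{The Markov property.} Condition on the clusters of some given sites, and on the currents on all edges touching them. Then the remaining configuration has the law defined above for the complement $H$ of these clusters.

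\emph{Factorization.} The probability that a given set $S$ is a plain cluster is $w(S)f_h(S)f_{h+k}(S)$. Here $w(S)$ is the total weight of the pairs of sourceless currents on the lattice edges of $S$ whose sum connects $S$, and it does not depend on the fields. The factor $f_h(S)$ is the total weight of the sourceless currents on $\T\setminus S$ in field $h$, divided by the same quantity for $\T$.

\subsection{Clusters for the $\varphi^4$ model}\label{S2phi}
Consider the walk on $\T$ that jumps along each edge at rate $\beta$ and is killed at rate $1$, and let $\kappa=2d\beta+1$. Its Green's function is the covariance of the Gaussian free field $\Gamma$ with density proportional to $\exp(\beta\sum_{x\sim y}\Gamma_x\Gamma_y-\frac\kappa2\sum_x\Gamma_x^2)$. Define measures on paths by
\[
\nu_{xy}(F)=\int_0^\infty E_x\big[F(X_{[0,t]});X_t=y\big]dt,\qquad\nu=\sum_{x,y}\nu_{xy}.
\]
We call loops and paths \emph{strands}, and write $\ell_s(z)$ for the time spent at $z$ by the strand $s$.

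We use two forms of the isomorphism theorem (see \cite{LJ}; both follow by comparing Laplace transforms). The first is that
\begin{equation}\label{dynkin}
E[\Gamma_x\Gamma_yF(\Gamma^2/2)]=\int E[F(\Gamma^2/2+\ell_s)]\,\nu_{xy}(ds).
\end{equation}
The second concerns the law of $\Gamma$ reweighted by $\exp(t\sum_x\Gamma_x)$. Under it, $\Gamma^2/2$ is distributed as the occupation field of the union of a critical loop-soup (one-point loops included) and an independent Poisson process of paths with intensity $(t^2/2)\nu$.

Let $\sigma,\sigma'$ be independent with laws $\av\cdot,\av\cdot'$. The rotated fields $(\sigma'\pm\sigma)/\sqrt2$ are subject to the external fields $t_+=(2h+k)/\sqrt2$ and $t_-=k/\sqrt2$. If $L^\pm=(\sigma'\pm\sigma)^2/4$ and $L=L^++L^-$, then
\begin{equation}\label{rot}
L=\frac{\sigma^2+\sigma'^2}2,\qquad L^+-L^-=\sigma\sigma',\qquad\sigma^4+\sigma'^4=6L^2-4(L^+)^2-4(L^-)^2 .
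\end{equation}
Since $t_-^2/2=k^2/4$ and $t_+^2/2=k^2/4+h(h+k)$, the law of $(L^+,L^-)$ can be obtained as follows. Take, independently,
\begin{itemize}
\item for each colour $\pm$, a critical loop-soup,
\item for each colour $\pm$, a Poisson process of \emph{marking paths} with intensity $(k^2/4)\nu$,
\item for the colour $+$ only, a Poisson process of \emph{anchoring paths} with intensity $h(h+k)\nu$.
\end{itemize}
Let $L^\pm$ be the occupation field of the strands of colour $\pm$, and reweight by the bounded function
\[
\exp\sum_z\Big(-V(L(z))+4\lambda L^+(z)^2+4\lambda L^-(z)^2\Big),\qquad V(t)=6\lambda t^2+(2\rho-\kappa)t .
\]

Given the strands, consider the triples $e=(s,s',z)$, where $z$ is a site and $(s,s')$ is an ordered pair of possibly equal strands of the same colour. Independently for each triple, put between $s$ and $s'$ a Poisson number $j_e$ of \emph{links at $z$}, with mean $I_e=4\lambda\ell_s(z)\ell_{s'}(z)$. These means add up to $4\lambda\sum_z(L^+(z)^2+L^-(z)^2)$. So, with respect to the Poisson law of the strands and counting measure for the $j_e$, the configuration has a density proportional to
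\begin{equation}\label{dens}
e^{-\sum_zV(L(z))}\ \prod_e\frac{I_e^{j_e}}{j_e!}\ 1\{\text{linked strands have the same colour}\}.
\end{equation}

A \emph{cluster} is now a connected component of the set of strands for the links. There are finitely many links, so each cluster has finitely many strands. A cluster is \emph{anchored} if it contains an anchoring path, \emph{marked} if it is not anchored and contains a marking path, and \emph{plain} otherwise. Its occupation field is $L_S=\sum_{s\in S}\ell_s$.

Apply the Mecke formula to the strands of one or two clusters, and use $V(t+t')=V(t)+V(t')+12\lambda tt'$ in \eqref{dens}. This gives the analogues of the two properties above.

\emph{The Markov property.} Let $E_\mu$ refer to the construction reweighted by $e^{-\sum_z\mu(z)L(z)}$, which corresponds to giving the mass $\mu$ to both copies. Write $\omega$ for the configuration. Then for $\Phi\ge0$,
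\begin{equation}\label{markov}
E\sum_{S\ne S'}\Phi\big(S,S',\omega\setminus(S\cup S')\big)=E\sum_{S\ne S'}E_{12\lambda(L_S+L_{S'})}\big[\Phi(S,S',\cdot)\big],
\end{equation}
where the sums run over ordered pairs of distinct clusters.

\emph{Factorization.} The mean measure of the plain clusters is $f_h(S)f_{h+k}(S)\,w(dS)$. Here $w$ does not depend on the fields, and $f_h(S)$ is the expectation of $\exp(-6\lambda\sum_zL_S(z)\sigma_z^2)$ in field $h$.

\subsection{The switching identity}
In both models, let $\La$ and $\Lm$ be the sums of the occupation fields of the anchored and of the marked clusters.

\begin{lemma}[Switching]\label{switch}
In both models, and in their depleted versions,
\[
\av{\sigma_x}\av{\sigma_x}'=E[\La(x)],\qquad
\av{\sigma_x\sigma_y}\av{\sigma_x\sigma_y}'=E\Big[\La(x)\La(y)+\sum_{D\text{ not anchored}}L_D(x)L_D(y)\Big].
\]
\end{lemma}

\begin{proof}
For the Ising model, this is the switching lemma in the form used in \cite{ADS}. Let us recall the argument. The product $\av{\sigma_x\sigma_y}\av{\sigma_x\sigma_y}'$ is the normalized weight of the pairs $(n,n')$ that both have sources $x$ and $y$. Fix $n+n'$, and view its restriction to the non-marking edges as a multigraph. Summing over $n$ amounts to counting the subgraphs of this multigraph whose vertices of odd degree are $x$ and $y$. There is none unless the multigraph connects $x$ to $y$. If it does, switching along a path from $x$ to $y$ is a bijection onto the even subgraphs. The product is therefore the probability that $x$ and $y$ are in the same cluster or are both in anchored clusters. Taking $y$ to be the ghost gives the first identity.

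For the $\varphi^4$ model, switching the colour of a cluster that is not anchored changes neither $L$ nor the density \eqref{dens}. Condition on everything but the colours. The anchored clusters then have colour $+$, and the other clusters have independent fair colours. Both identities now follow from $L^+-L^-=\sigma\sigma'$. A mass is a reweighting by a function of $L$, so it does not affect the argument.
\end{proof}

It follows that the marked clusters detect the change in magnetization.

\begin{lemma}\label{theta}
The density $\theta=E[\Lm(0)]$ satisfies $\theta\ge(M'-M)^2/2$.
\end{lemma}

\begin{proof}
In both models, the total occupation at $0$ has mean $(\av{\sigma_0^2}+\av{\sigma_0^2}')/2$. By Lemma \ref{switch} and factorization,
\[
\theta=\frac{\av{\sigma_0^2}+\av{\sigma_0^2}'}2-MM'-\int L_S(0)f_hf_{h+k}\,dw .
\]
The same formula applies when both fields equal $h$, or both equal $h+k$. There is then no marked cluster, so that
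\[
\int L_S(0)f_h^2\,dw=\av{\sigma_0^2}-M^2,\qquad\int L_S(0)f_{h+k}^2\,dw=\av{\sigma_0^2}'-M'^2 .
\]
It remains to use $f_hf_{h+k}\le(f_h^2+f_{h+k}^2)/2$.
\end{proof}

\section{Proof of the H\"older continuity}\label{S3}

Define
\[
\mathcal D(y)=E\sum_{S\ne S'\text{ marked}}L_S(0)L_{S'}(y).
\]
For the Ising model, this is the probability that $0$ and $y$ lie in two different marked clusters. We will average it against a zero-field two-point function.

\begin{proposition}[The gluing estimate]\label{glue}
Let $b\in(0,1/4)$ for the Ising model and $b=1/12$ for the $\varphi^4$ model. Let $0<\beta_0\le\tilde\beta\le\beta$. Denote by $g(x,y)=g(y-x)$ the two-point function on $\T$ with parameters $(\tilde\beta,0)$, and let $R=\sum_yg(y)$. Then
\[
\sum_yg(y)\mathcal D(y)\le C(1+R)^2\sum_z\min\big(g(z),k^b\big),
\]
where $C$ may also depend on $\beta_0$.
\end{proposition}

We postpone its proof, and first explain why it implies the theorem.

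\begin{proof}[Proof of Theorem \ref{thm2} using Proposition \ref{glue}]
Let $b'=(8d+12)a$. Since $a<a_*$, we can choose $b$ as in the proposition with $b>b'$. Our main task is to show that
\begin{equation}\label{goal}
m(\beta,h+k)-m(\beta,h)\le Ck^a .
\end{equation}
We may assume that $k$ is small, so that
\[
R:=k^{-2b'/(2d+3)}=k^{-8a}
\]
is large. We take $N$ large compared with $R$.

\smallskip
\emph{Step 1: Choice of $\tilde\beta$.} If the susceptibility on $\T$ at $(\beta,0)$ is at most $R$, then concavity gives $M'-M\le kR\le k^a$. Otherwise, by continuity, there is $\tilde\beta\le\beta$ for which $\sum_yg(y)=R$. We work in this second case in Steps 1 to 3.

Applying \eqref{sl} with $S=\{0\}$ and summing over $y$ gives $R\le C+C\tilde\beta R$. Hence $\tilde\beta$ is at least some constant $\beta_0>0$. Next, there is $r\le CR$ such that $2d\tilde\beta\sum_{|u|_\infty=r}g(u)\le1/e$. Applying \eqref{sl} with $S=\Lambda_r$ gives
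\[
g(y)\le e^{-1}\max_{|u'|_\infty\le r+1}g(y-u')\qquad\text{for }|y|_\infty>r.
\]
By iteration, $g(y)\le Ce^{-c|y|/R}$. Therefore
\[
\sum_z\min(g(z),k^b)\le k^{b'}\sum_zg(z)^{1-b'/b}\le CR^dk^{b'},
\]
and the proposition yields
\begin{equation}\label{different}
\sum_yg(y)\mathcal D(y)\le CR^{d+2}k^{b'}=CR^{1/2}.
\end{equation}

\smallskip
\emph{Step 2: Two points in the same cluster.} The Fourier transform of $g$ satisfies $0\le\hat g\le R$. The covariance of a translation-invariant random field $X$ on $\T$ also has a non-negative Fourier transform. By Parseval's identity,
\begin{equation}\label{pd}
\sum_yg(y)E[X(0)X(y)]\ge R\,E[X(0)]^2 .
\end{equation}
Using Lemma \ref{switch}, and \eqref{pd} for $X=\La$, we get
\begin{align*}
\sum_yg(y)\,E\sum_{D\text{ not anchored}}L_D(0)L_D(y)
&\le\sum_yg(y)\big(\av{\sigma_0\sigma_y}\av{\sigma_0\sigma_y}'-M^2M'^2\big)\\
&\le C\sum_yg(y)\big(\av{\sigma_0;\sigma_y}+\av{\sigma_0;\sigma_y}'\big).
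\end{align*}
We bound the last sum in Fourier space. By concavity, the two truncated functions have sum at most $C/h$, which takes care of the zero mode. For the other modes we use \eqref{ir}, both for $g$ and for the truncated functions. The sum is thus at most
\begin{equation}\label{same}
\frac{CR}{hN^d}+\frac C{N^d}\sum_{q\ne0}\frac{\min(R,|q|^{-2})}{|q|^2}\le\frac{CR}{hN^d}+CR^{1/2}.
\end{equation}
The last inequality is where we use $d\ge3$.

\smallskip
\emph{Step 3: Conclusion for the field.} Apply \eqref{pd} to $X=\Lm$, and split $\Lm(0)\Lm(y)$ according to whether the two clusters are equal or not. By \eqref{different} and \eqref{same},
\[
R\theta^2\le CR^{1/2}+\frac{CR}{hN^d}.
\]
Lemma \ref{theta} then shows that $(M'-M)^4\le Ck^{4a}+C/(hN^d)$. This bound also holds in the first case of Step 1. Letting $N\to\infty$ proves \eqref{goal}.

\smallskip
\emph{Step 4: Changing the temperature.} Let $\psi_N$ be smooth functions of $(\beta,h)$ that converge to $\psi$ for $h>0$, and that satisfy
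\begin{equation}\label{dom}
|\partial_\beta\psi_N|+|\partial_h\psi_N|\le C\,\partial_hm_N
\end{equation}
on bounded sets. By \eqref{ghs}, one example is $\psi_N=m_N$. For $0\le t\le\eps\le1$, integrate along the three segments
\[
(\beta,h)\to(\beta,h+t)\to(\beta+\eps,h+t)\to(\beta+\eps,h).
\]
Average over $t\in[0,\eps]$ and let $N\to\infty$. By \eqref{goal}, applied with $T+1$ in place of $T$, the first and last segments contribute at most $C\eps^a$. The middle one contributes at most
\[
\frac C\eps\int_\beta^{\beta+\eps}\big(m(s,h+\eps)-m(s,h)\big)ds\le C\eps^a .
\]
Increments of $\psi$ in $h$ are bounded directly by \eqref{dom} and \eqref{goal}. Hence $\psi$ is $a$-H\"older on $[0,T]\times(0,T]$, and so is its extension to $h=0$ by right limits.
\end{proof}

\section{Gluing two clusters of currents}\label{S4}

We now prove Proposition \ref{glue} for the Ising model. Let $\mathcal G$ be generated by the currents on the ghost edges and by the parities of $n$ and $n'$ on the lattice edges. Given $\mathcal G$, the lattice edges are independent, and an edge on which both currents are even is open with probability
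\[
p=1-(\cosh\beta)^{-2}=\tanh^2\beta\ge\tanh^2\beta_0 .
\]
We can therefore use i.i.d.\ Bernoulli variables $\xi_e$ of parameter $p$, independent of $\mathcal G$, and declare a lattice edge $e$ open when one of its two parities is odd or $\xi_e=1$.

Call a lattice edge a \emph{contact} if it joins a marked cluster to another cluster that is marked or anchored. By symmetry, all edges have the same probability $A$ of being a contact.

\begin{lemma}[Contacts are rare]\label{contact1}
For each $b\in(0,1/4)$, one has $A\le Ck^{2b}$.
\end{lemma}

\begin{proof}
For $S\subset\T$, let $Y(S)$ be the sum of $p-\xi_e$ over the lattice edges with at least one endpoint in $S$. Let $U_{\mathrm a}$ be the union of the anchored clusters, and $U$ the union of the anchored and marked ones. Each of these is the union of the clusters that meet some $\mathcal G$-measurable set. Whether $e$ has an endpoint in such a union does not depend on $\xi_e$. Hence $E[Y(U_{\mathrm a})]=E[Y(U)]=0$.

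The edges that are counted twice in $Y(U_{\mathrm a})+\sum_{S\text{ marked}}Y(S)$ are exactly the contacts, and $\xi_e=0$ on each of them. Subtracting $Y(U)$ and taking expectations gives
\begin{equation}\label{akn}
p\,dN^dA=E\sum_{S\text{ marked}}Y(S).
\end{equation}

Let $\gamma=1-2b>1/2$. Given $\mathcal G$, explore the cluster $S$ of a site $x$ by revealing one at a time the variables $\xi_e$ of the edges that touch the part already found. When the exploration ends, continue with fresh variables. The partial sums of $p-\xi_e$ form a centered random walk $(W_j)$ with steps bounded by $1$, independent of $\mathcal G$. By Hoeffding's inequality, all moments of $B_x=\sup_{j\ge1}|W_j|/j^\gamma$ are bounded. Moreover, $Y(S)\le B_x(2d|S|)^\gamma$.

Each marked cluster meets the $\mathcal G$-measurable set $\mathcal M$ of the sites whose marking edge is open. The mean current on a marking edge is $kM'\le k$, so $E|\mathcal M|\le kN^d$. By H\"older's and Jensen's inequalities, the right-hand side of \eqref{akn} is at most
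\[
E\Big[\Big(\sum_{x\in\mathcal M}B_x^{1/(1-\gamma)}\Big)^{1-\gamma}\Big](2dN^d)^\gamma\le Ck^{1-\gamma}N^d.\qedhere
\]
\end{proof}

For $H\subset\T$, let $g_H$ be the two-point function on $H$ with parameters $(\tilde\beta,0)$. Fix sites $u\sim u'$ and $v\sim v'$. Let $\mathcal E=\mathcal E(u',u,v,v')$ be the event that $u'$ and $v'$ lie in two different marked clusters, and that $u$ and $v$ lie in the complement $H$ of these two clusters.

\begin{lemma}[Inserting a connection]\label{insert}
One has $E[1_{\mathcal E}\,g_H(u,v)^2]\le A/p$.
\end{lemma}

\begin{proof}
Let $\mathcal E'\subset\mathcal E$ be the event that, in addition, $u$ and $v$ are in the same cluster or are both in anchored clusters. By the Markov property, Lemma \ref{switch} in $H$, and Griffiths' inequalities,
\[
P[\mathcal E']=E\big[1_{\mathcal E}\av{\sigma_u\sigma_v}_H\av{\sigma_u\sigma_v}'_H\big]\ge E[1_{\mathcal E}\,g_H(u,v)^2].
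\]
On $\mathcal E'$, we have $\xi_{uu'}=0$. Change this variable to $1$. The cluster of $v'$ is unaffected, so it is still marked and does not contain $v$. The cluster of $v$ either is anchored or now contains the former cluster of $u'$. In both cases, $vv'$ is a contact. The change is injective and multiplies probabilities by $p/(1-p)$, so $P[\mathcal E']\le A/p$.
\end{proof}

It remains to see that $g_H(u,v)$ cannot be too small for all choices of $u$ and $v$, whatever the shapes of the two clusters. This is what the Simon--Lieb inequality provides.

\begin{proof}[Proof of Proposition \ref{glue} for the Ising model]
Suppose that $0$ and $y$ lie in different marked clusters $S$ and $S'$, and let $H=\T\setminus(S\cup S')$. By \eqref{sl} for the set $\T\setminus S'$,
\[
g(0,y)\le\tilde\beta\sum_{v\notin S',\ v'\in S',\ v\sim v'}g_{\T\setminus S'}(0,v)\,g(v',y).
\]
If $v\in S$, then $vv'$ is a contact, and we use $g_{\T\setminus S'}\le g$. If $v\in H$, we apply \eqref{sl} again, in the graph $\T\setminus S'$ and for the set $H$:
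\[
g_{\T\setminus S'}(v,0)\le\tilde\beta\sum_{u\in H,\ u'\in S,\ u\sim u'}g_H(v,u)\,g(u',0).
\]
Taking expectations, and summing over ordered pairs of neighbours, we obtain
\[
g(y)\mathcal D(y)\le CA\sum_{v\sim v'}g(0,v)g(v',y)+C\sum_{u'\sim u}\sum_{v\sim v'}g(0,u')\,E[1_{\mathcal E}\,g_H(u,v)]\,g(v',y).
\]
The last expectation is at most $g(u,v)$. It is also at most $(A/p)^{1/2}\le Ck^b$, by the Cauchy--Schwarz inequality and the two lemmas. Summing over $y$ gives
\[
\sum_yg(y)\mathcal D(y)\le CR^2k^{2b}+CR^2\sum_z\min(g(z),k^b).
\]
Since $g(0)=1$, the first term is absorbed by the term $z=0$ of the second.
\end{proof}

\section{Gluing two clusters of loops}\label{S5}

We turn to the $\varphi^4$ model. The plan is the same, with links in place of the variables $\xi_e$. Different clusters can now visit the same site, and contacts are measured by
\[
K(z)=\sum_{S\text{ marked}}L_S(z)\big(\La(z)+\Lm(z)-L_S(z)\big)\le L(z)^2 .
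\]
By \eqref{rot}, all moments of $L(z)$ are bounded. The same is then true of the number $J(z)$ of links at $z$.

\begin{lemma}[Contacts are rare]\label{contact2}
One has $E[K(0)]\le Ck^{1/3}$.
\end{lemma}

\begin{proof}
For a set $S$ of strands, let $I(S)$ and $Y(S)$ be the sums of $I_e$ and of $I_e-j_e$ over the triples $e$ with at least one strand in $S$. Define $U_{\mathrm a}$ and $U$ as in Lemma \ref{contact1}. Given the coloured strands, whether $e$ has a strand in $U$ does not depend on $j_e$, and likewise for $U_{\mathrm a}$. Hence $E[Y(U)]=E[Y(U_{\mathrm a})]=0$.

The quantity $Y(U_{\mathrm a})+\sum_{S\text{ marked}}Y(S)-Y(U)$ is the sum of $I_e$ over the triples that join a marked cluster to another marked or anchored cluster of the same colour. Given the uncoloured configuration, two such clusters have the same colour with probability $1/2$. Therefore
\[
2\lambda N^dE[K(0)]\le E\sum_{S\text{ marked}}Y(S).
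\]

Given the coloured strands, explore the cluster $S$ of a marking path $s$. At each step, take a strand already found and reveal all the remaining variables $j_e$ that involve it. The numbers of links found at the successive steps can be realized as consecutive increments of a Poisson process $\Pi$ of rate one. Then
\[
Y(S)=I(S)-\Pi(I(S))\le B_s(1+I(S))^{2/3},\qquad B_s=\sup_{t\ge0}\frac{|t-\Pi(t)|}{(1+t)^{2/3}}.
\]
The law of $B_s$ does not depend on the strands. Doob's inequality on dyadic intervals shows that it has a finite fourth moment. Let $\mathcal N$ be the number of marking paths. Since $\sum_SI(S)\le8\lambda\sum_zL(z)^2$, H\"older's inequality gives
\[
E\sum_{S\text{ marked}}Y(S)\le C\,E[\mathcal N]^{1/3}\big(E[\mathcal N]+N^d\big)^{2/3}.
\]

It remains to check that $E[\mathcal N]\le CkN^d$. In the partition function $Z$ of the two copies, each path of colour $\pm$ carries a factor $t_\pm^2$, and $t_\pm$ appears nowhere else. The mean number of these paths is therefore $(t_\pm/2)\,\partial_{t_\pm}\log Z\le Ct_\pm N^d$. Each of them is a marking path with probability $t_-^2/t_\pm^2$. As $t_+\ge t_-=k/\sqrt2$, the bound follows.
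\end{proof}

Let $\av\cdot_\mu$ be the measure with parameters $(\tilde\beta,0)$ and mass $\mu$, and let $g_\mu$ be its two-point function. The role of the Simon--Lieb inequality will be played by the following bound, whose proof follows the random walk method of \cite{BFS}.

\begin{lemma}\label{resolvent}
For all masses $\mu$ and $\eta$,
\[
g_\eta(x,y)\le g_{\eta+\mu}(x,y)+\sum_ug_{\eta+\mu}(x,u)\,\mu(u)\,g(u,y).
\]
\end{lemma}

\begin{proof}
In this proof, $\kappa$ and $\nu_{xy}$ are those associated with $\tilde\beta$. By \eqref{dynkin}, $g_\eta(x,y)=\int\Psi_\eta(\ell_s)\,\nu_{xy}(ds)$, where
\[
\Psi_\eta(\ell)=e^{-\sum_z\left(4\lambda\ell(z)^2+(2\rho-\kappa+\eta(z))\ell(z)\right)}\ \big\langle e^{-4\lambda\sum_z\ell(z)\sigma_z^2}\big\rangle_\eta .
\]
The logarithm of the last factor is $-4\lambda\int_0^1\sum_z\ell(z)\av{\sigma_z^2}_{\eta+8\lambda t\ell}\,dt$, which increases with $\eta$ by Griffiths' inequalities. This gives the first of the two relations
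\[
e^{-\mu\cdot\ell}\,\Psi_\eta(\ell)\le\Psi_{\eta+\mu}(\ell),\qquad\Psi_\eta(\ell+\ell')=\Psi_\eta(\ell)\,\Psi_{\eta+8\lambda\ell}(\ell'),
\]
and the second follows from the definition.

For a path $s$ of duration $\zeta$, insert in the integral the identity
\[
1=e^{-\mu\cdot\ell_s}+\int_0^\zeta\mu(s(t))\,e^{-\mu\cdot\ell_{s[0,t]}}\,dt .
\]
The first term contributes at most $g_{\eta+\mu}(x,y)$. In the second, cutting the path at time $t$ turns $\nu_{xy}(ds)\,dt$ into $\sum_u\nu_{xu}\otimes\nu_{uy}$. If the first piece has occupation field $\ell$, then the second piece integrates to $g_{\eta+8\lambda\ell}(u,y)\le g(u,y)$. The first piece then integrates to at most $g_{\eta+\mu}(x,u)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{glue} for the $\varphi^4$ model]
Below, sums over $S,S'$ run over ordered pairs of distinct marked clusters, and we write $\mu=12\lambda L_S$ and $\mu'=12\lambda L_{S'}$. Two applications of Lemma \ref{resolvent} give
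\[
g(0,y)\le\sum_{u,v}\big(1_{u=0}+g(0,u)\mu(u)\big)\,g_{\mu+\mu'}(u,v)\,\big(1_{v=y}+\mu'(v)g(v,y)\big).
\]
Multiply by $L_S(0)L_{S'}(y)$, sum over $S,S'$ and take expectations. With $\bar g(x,y)=g(x,y)+1_{x=y}$, we get
\begin{equation}\label{sum}
g(y)\mathcal D(y)\le C\sum_{u,v}\bar g(0,u)\,F(u,v,y)\,\bar g(v,y),
\end{equation}
where
\[
F(u,v,y)=E\Big[(1+L(0))(1+L(y))\sum_{S,S'}L_S(u)L_{S'}(v)\,g_{\mu+\mu'}(u,v)\Big].
\]
The moment bounds give $F\le Cg(u,v)$. Together with the Cauchy--Schwarz inequality, they also give
\[
F^2\le C\,E\sum_{S,S'}L_S(u)L_{S'}(v)\,g_{\mu+\mu'}(u,v)^2 .
\]
By Griffiths' inequalities, $g_{\mu+\mu'}(u,v)^2$ is at most the product of the two-point functions of our two copies with mass $\mu+\mu'$. We apply Lemma \ref{switch} to this product, and then \eqref{markov}. This yields
\begin{equation}\label{three}
F^2\le C\,E\sum_{S,S'}L_S(u)L_{S'}(v)\Big(\La(u)\La(v)+\sum_DL_D(u)L_D(v)\Big),
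\end{equation}
where $D$ runs over the clusters other than $S$ and $S'$ that are not anchored.

The first term in \eqref{three} contributes at most $CE[L(u)^2K(v)]$. In the second, we may require $S$ and $D$ to have the same colour, at the cost of a factor $2$. Then $4\lambda L_S(u)L_D(u)$ is the sum of $I_e$ over the triples $e=(s,s',u)$ with $s\in S$ and $s'\in D$. Adding a link at such a triple turns $S\cup D$ into a marked cluster different from $S'$. In the new configuration $\omega+e$, we thus have $K(v)\ge L_D(v)\sum_{S'\ne S,D}L_{S'}(v)$. Since $e$ determines $S$ and $D$, the second term contributes at most a constant times
\[
E\sum_{e\text{ at }u}I_e\,K(v)(\omega+e)=E[J(u)K(v)],
\]
where the equality is the Mecke formula for the links given the coloured strands.

By the Cauchy--Schwarz inequality, the moment bounds and Lemma \ref{contact2},
\[
F^2\le C\,E\big[(L(u)^2+J(u))K(v)\big]\le C\,E[K(v)]^{1/2}\le Ck^{1/6}.
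\]
So $F\le C\min(g(u,v),k^{1/12})$. Summing \eqref{sum} over $y$ completes the proof.
\end{proof}

\section{Consequences for local observables and boundary conditions}\label{S6}

In this section we consider the Ising model. The standard facts that we use can be found in \cite[Chapter 3]{FV}.

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Suppose that $f$ depends on the spins in a finite set $S$, and let $\bar f=\|f\|_\infty\sum_{x\in S}\sigma_x$. The functions $\bar f\pm f$ are increasing. The FKG inequality therefore gives $|\av{f_1;f_2}|\le\av{\bar f_1;\bar f_2}$ for any two local functions. Take $f_1=f$, take $f_2=\sigma_x$ or $f_2=\sigma_x\sigma_y$, and sum over sites or edges. This shows that the expectation $\psi_N$ of $f$ on $\T$ satisfies \eqref{dom}, with a constant that depends on $f$. For $h>0$ the Gibbs measure is unique, so $\psi_N\to\av f^+_{\beta,h}$. The plus state is right-continuous at $h=0$. Step 4 of Section \ref{S3} now gives the claim.

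(2) Let $P_n(h)$ be the logarithm of the partition function in $\Lambda_n$ with plus boundary conditions, divided by $|\Lambda_n|$. Let $P(h)$ be its limit. Tiling a large box by copies of $\Lambda_n$ shows that $|P_n-P|\le C/n$. Since $\Lambda_n\subset x+\Lambda_{2n}$ for $x\in\Lambda_n$, monotonicity in the domain and convexity give
\[
\av{\sigma_0}^+_{\Lambda_{2n},\beta,h}\le\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\av{\sigma_x}^+_{\Lambda_n,\beta,h}\le\frac{P_n(h+k)-P_n(h)}k\le m(\beta,h+k)+\frac C{nk}.
\]
We conclude by applying Theorem \ref{thm2} and choosing $k=n^{-1/(1+a)}$. Boxes of odd radius are covered by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $d=3$ we have $a_*=1/144$, so we can take $a=1/149$, for which $a/(1+a)=1/150$. Since $m(\beta,0)=0$ for $\beta<\beta_c$, Theorem \ref{thm2} shows that $m(\beta_c,0)=0$. Comparing $m(\beta,h)$ with $m(\min(\beta,\beta_c),0)=0$ gives the first bound for $\beta,h\le\beta_c+1$. For the other values it is trivial, because $m\le1$. The second bound is Corollary \ref{cor}(2) at $(\beta_c,0)$.
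\end{proof}

The same comparison shows that the $\varphi^4$ model on $\Z^3$ satisfies $m(\beta,h)\le C(h+(\beta-\beta_c)_+)^a$ on bounded sets of parameters, for every $a<1/432$ and every coupling $\lambda>0$.

\end{document}
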